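\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\loc}{{\rm loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\data}{\textnormal{\texttt{data}}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\title{Nonuniformly elliptic De Giorgi theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bounded scalar minimizers of autonomous $(p,q)$-elliptic integrals are locally H\"older continuous, however large $q$ is, provided $n\le 2p+1$. If instead $n>2p+1$ and $n\ge6$, there is a smooth integrand with a bounded minimizer that is discontinuous along a segment.
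\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we find the range in which De Giorgi's continuity theorem \cite{DG} withstands every polynomial rate of nonuniform ellipticity. We consider scalar minimizers of
\begin{equation}\label{fun}
w\mapsto \mathcal F(w,\Omega):=\int_\Omega F(Dw)\dx,\qquad \Omega\subset\R^n,
\end{equation}
where, for large $|z|$,
\begin{equation}\label{pq}
|z|^{p-2}\,\mathbb I\lesssim \partial_{zz}F(z)\lesssim |z|^{q-2}\,\mathbb I,\qquad 1<p\le q<\infty .
\end{equation}
We ask whether a bounded minimizer must be continuous when $q$ is arbitrary. For $p\ge2$ this turns out to be so exactly when
\begin{equation}\label{crit}
n\le 2p+1 .
\end{equation}
The same answer holds for every $p>1$ in all dimensions other than four and five. In particular, for uniformly convex integrands of polynomial growth, bounded minimizers are H\"older continuous up to dimension five, and can be discontinuous from dimension six on.

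Since the work of Marcellini \cite{M1,M2}, the regularity theory under \eqref{pq} has rested on gap bounds, that is, on the closeness of $q$ to $p$. Minimizers are locally bounded if $1/p-1/q\le1/(n-1)$, by Hirsch \& Sch\"affner \cite{HS}. They are locally Lipschitz if $q/p<1+2/(n-1)$, by Bella \& Sch\"affner \cite{BS}. Estimates for \eqref{fun} are also the input of the nonuniformly elliptic Schauder theory of De Filippis \& Mingione \cite{DM}, which the same authors later brought to the range $q/p<1+\alpha/n$ for $\alpha$-H\"older coefficients \cite{DM2}.

The usual justification for gap bounds in the autonomous case, see \cite[Remark 1]{DM}, comes from the examples of Giaquinta \cite{Gia}, Marcellini \cite{M2} and Hong \cite{Hong}. Those minimizers are unbounded. They give no information on bounded ones, such as the solutions to Dirichlet problems with bounded data. For bounded minimizers, the general dimension-free results require $q\le p+2$ or a stronger condition \cite{AT,Bil,CKP,Choe,ELM}. On the other hand, no gap bound is needed for orthotropic integrands with exponents at least two, as shown by Bousquet \& Brasco \cite{BB}. It was therefore unclear whether boundedness is the only obstruction to regularity. We show that it is not, and also that a good deal of regularity survives with no gap bound at all. The argument has three main points.

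\begin{itemize}
\item We work with the stress $\sigma=\partial_zF(Du)$ and the inequality $\diver\diver(\sigma\otimes\sigma)\ge0$, in which the ellipticity ratio does not appear. Testing it with a concave function of $u$, in the spirit of Bernstein's method, shows that the dual energy density $F^*(\sigma)$ is locally square integrable. This leads to $Du\in L^{s}_{\loc}$ for some $s>2p$, in every dimension.
\item The differences $u(\cdot+h)-u$ obey the maximum principle, so it is enough to estimate them on spheres. Morrey's embedding applies there when $s>n-1$. This accounts for \eqref{crit}.
\item The counterexample nearly saturates the $L^2$-bound. We build barriers on a sequence of shrinking boxes in $\R^{n-1}$. At each step two sides of the box shrink by a factor $\rho$, and the energy level $t$ grows by almost $1/\rho$. Cycling through the coordinates gives $t\approx r^{-(n-1)/2}$ on a box of size about $r$. At level $t$, convexity in the remaining variable $x_n$ can absorb errors of size almost $t$. The $p$-elliptic part of $F$ produces errors of size $r^{-p}$, and these are harmless when $2p<n-1$.
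\end{itemize}

\section{Results}

\subsection{Basic notation}
Throughout, $\Omega\subset\R^n$ is bounded and open, and $n\ge2$. We fix $1<p\le q<\infty$, $0<\nu\le L$ and $\mu\in[0,1]$. We write $\data\equiv(n,p,q,\nu,L)$ and $H_\mu(z):=|z|^2+\mu^2$. The H\"older conjugates of $p,q$ are $p',q'$, and $\osc$ denotes the essential oscillation. Generic constants $c,\chi\ge1$ may change from line to line. The integrand satisfies
\begin{equation}\label{ass}
\begin{cases}
F\in C^1(\R^n)\cap C^2(\R^n\setminus\{0\})\\
\nu[H_\mu(z)]^{p/2}\le F(z)\le L[H_1(z)]^{q/2}\\
\nu[H_\mu(z)]^{(p-2)/2}|\xi|^2\le\partial_{zz}F(z)\xi\cdot\xi
\end{cases}
\end{equation}
for $z\ne0$ and $\xi\in\R^n$. In particular, $F$ is strictly convex. The standard $(p,q)$-setting, which is that of \cite{DM}, also includes
\begin{equation}\label{up}
|\partial_{zz}F(z)|\le L[H_\mu(z)]^{(q-2)/2}+L[H_\mu(z)]^{(p-2)/2}.
\end{equation}
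Our regularity theorems do not need \eqref{up}. Our counterexample satisfies it.

\begin{definition}
We call $u\in W^{1,1}_{\loc}(\Omega)$ a minimizer of $\mathcal F$ if, on each ball $B\Subset\Omega$, the energy $\mathcal F(u,B)$ is finite and does not exceed $\mathcal F(w,B)$ for any $w\in u+W^{1,1}_0(B)$.
\end{definition}

\subsection{Regularity without gap bounds}
Set
\begin{equation}\label{s}
s:=2p+\frac{2(p-1)}{q-1}>2p .
\end{equation}

\begin{theorem}\label{t1}
Let $u$ be a locally bounded minimizer of $\mathcal F$, under assumptions \eqref{ass}. If $n\le2p+1$, or more generally if $s>n-1$, then $u\in C^{0,\alpha}_{\loc}(\Omega)$ with $\alpha:=1-(n-1)/s$. For every ball $B_r\Subset\Omega$,
\[
[u]_{0,\alpha;B_{r/64}}\le c\,r^{1-\alpha}\Big(1+\frac{\osc_{B_r}u}{r}\Big)^{\chi},
\]
where $c$ and $\chi$ depend only on $\data$.
\end{theorem}

Behind Theorem \ref{t1} there is an estimate that puts no restriction on $n$, $p$ or $q$.

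\begin{theorem}\label{t2}
Let $u$ be a locally bounded minimizer of $\mathcal F$, under assumptions \eqref{ass}, and let $V:=[H_\mu(Du)]^{(p-2)/2}Du$. Then
\[
Du\in L^s_{\loc}(\Omega),\qquad \partial_zF(Du)\in L^{2q'}_{\loc}(\Omega),\qquad V\in W^{1,2}_{\loc}(\Omega).
\]
For every ball $B_r\Subset\Omega$,
\[
\frac1{r^n}\int_{B_{r/8}}\big(|Du|^s+|\partial_zF(Du)|^{2q'}+r^2|DV|^2\big)\dx\le c\Big(1+\frac{\osc_{B_r}u}{r}\Big)^{\chi},
\]
where $c$ and $\chi$ depend only on $\data$.
\end{theorem}

For instance, when $p=2$, bounded minimizers belong to $W^{2,2}_{\loc}\cap W^{1,4}_{\loc}$ for every $q$ and every $n$.

\subsection{Discontinuous minimizers}

\begin{theorem}\label{t3}
Let $n\ge6$ and $1<p<(n-1)/2$. There exist an exponent $q<\infty$, an integrand $F\in C^\infty(\R^n)$ satisfying \eqref{ass}--\eqref{up} with $\mu=1$, a box $\Omega=\Omega'\times(-1,1)$ centred at the origin, and a minimizer $u$ of $\mathcal F$ in $\Omega$, such that $0\le u\le1$ and
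\[
\osc_{B}u\ge1/2
\]
for every ball $B\subset\Omega$ centred on the segment $\{0\}\times(-1,1)$.
\end{theorem}

Condition \eqref{crit} always holds when $n\le3$. When $p\ge2$, it can fail only if $n\ge6$. Hence Theorems \ref{t1} and \ref{t3} give the following.

\begin{corollary}[The critical dimension]\label{c1}
Assume that $p\ge2$, or that $n\notin\{4,5\}$. The following are equivalent.
\begin{itemize}
\item For every $q\ge p$ and every $F$ as in \eqref{ass}--\eqref{up}, all bounded minimizers of $\mathcal F$ are continuous.
\item $n\le2p+1$.
\end{itemize}
\end{corollary}

\begin{remark}[The exponent $2p$]\label{r1}
The minimizer in Theorem \ref{t3} is not in $W^{1,\tau}_{\loc}(\Omega)$ for any $\tau>n-1$; see Section \ref{end}. Taking $p$ close to $(n-1)/2$, we see that the factor $2$ in the gap-free conclusion $Du\in L^{2p}_{\loc}$ cannot be increased.
\end{remark}

\begin{remark}[What remains open here]
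Corollary \ref{c1} leaves out the cases $n=4$, $p<3/2$ and $n=5$, $p<2$. We do not determine the least $q$ for which Theorem \ref{t3} holds, nor the optimal gap bound for Lipschitz continuity.
\end{remark}

\subsection{Related results and sources of the methods}
The closest counterexamples concern linear growth. There, De Filippis \cite{DF} found bounded non-Lipschitz minimizers of autonomous area-type integrals, and Gmeineder \cite{Gm} found BV-minimizers with an interior jump. In the superlinear scalar case, bounded discontinuous minimizers are known when the integrand depends on $x$, see Zhikov \cite{Z} and Fonseca, Mal\'y \& Mingione \cite{FMM}. In those examples the coefficient prescribes the singular set. See \cite[Section 1.1]{DF} for an account of the known scalar examples.

Several of our tools have earlier sources. The divergence structure of $\tr(D\sigma)^2$ is classical. Identities of this type give Sobolev regularity of the stress in the uniformly elliptic case, see Cianchi \& Maz'ya \cite{CM} and Guarnotta \& Mosconi \cite{GM}. Convex duality was applied to $(p,q)$-problems by Carozza, Kristensen \& Passarelli di Napoli \cite{CKP2}. The integration by parts against a bounded minimizer in Proposition \ref{p2} follows \cite{CKP,Choe,ELM}. Gaining one dimension by working on spheres is as in \cite{BS,Man}. In the counterexample, the convex dependence on an extra variable is borrowed from \cite{Gia,M2}, and the use of opposite quadrants recalls the checkerboard of \cite{Z}.

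\section{Preliminary facts}

We use two classical results. The first is the Hilbert--Haar theorem, combined with De Giorgi's theorem and Schauder theory; see \cite[Chapters 1, 8 and 10]{Giu}.

\begin{lemma}\label{hh}
Let $F\in C^\infty(\R^n)$ have a positive definite Hessian at every point. Let $B$ be a ball and $g\in C^\infty(\overline B)$. Then $\mathcal F(\cdot,B)$ has a minimizer $v$ among the Lipschitz functions equal to $g$ on $\partial B$. It belongs to $C^\infty(B)$, solves $\diver\partial_zF(Dv)=0$, and satisfies $\sup_B|v|\le\sup_{\partial B}|g|$.
\end{lemma}

The second is the Gagliardo--Nirenberg inequality on a sphere $\Sigma\subset\R^n$ whose radius lies in $[1/16,1]$. For $s>n-1$ and $\alpha=1-(n-1)/s$, it reads
\begin{equation}\label{gn}
\|v\|_{L^\infty(\Sigma)}\le c(n,s)\|v\|_{L^s(\Sigma)}^{\alpha}\|v\|_{W^{1,s}(\Sigma)}^{1-\alpha}.
\end{equation}
We also need a comparison principle.

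\begin{lemma}\label{comp}
Let $F\in C^2(\R^n)$ satisfy \eqref{ass}. Let $u\in W^{1,p}(\Omega)$ have finite energy and minimize $\mathcal F(\cdot,\Omega)$ in $u+W^{1,p}_0(\Omega)$. Let $O\subset\Omega$ be open and let $\phi\in C^2(\R^n)$ satisfy $\diver\partial_zF(D\phi)\ge0$ in $O$. If $(\phi-u)_+\in W^{1,p}_0(O)$, then $u\ge\phi$ a.e.\ in $O$.
\end{lemma}

\begin{proof}
Let $v:=(\phi-u)_+$ in $O$ and $v:=0$ elsewhere. Comparing $u$ with $u+v$ gives $\int_{\{v>0\}}[F(Du)-F(D\phi)]\dx\le0$. Therefore
\[
\int_{\{v>0\}}\big[F(Du)-F(D\phi)-\partial_zF(D\phi)\cdot(Du-D\phi)\big]\dx\le\int_O\partial_zF(D\phi)\cdot Dv\dx\le0 .
\]
Strict convexity forces $Dv=0$, so $v=0$.
\end{proof}

\section{A priori estimates for the stress}\label{apriori}

In this section $F\in C^\infty(\R^n)$ satisfies
\begin{equation}\label{smooth}
F(0)=0,\quad \partial_zF(0)=0,\quad F\le\tilde L H_1^{q/2},\quad \partial_{zz}F\ge\tilde\nu H_\mu^{(p-2)/2}\,\mathbb I,\quad 0<\mu\le2 .
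\end{equation}
The function $u\in C^\infty(B_1)$ solves $\diver\partial_zF(Du)=0$, and $|u|\le M$ with $M\ge1$. The constants $c,\chi$ depend only on $n,p,q,\tilde\nu,\tilde L$. We set
\begin{gather*}
\sigma:=\partial_zF(Du),\qquad A:=\partial_{zz}F(Du),\qquad S:=D^2u,\\
P:=\sigma\cdot Du,\qquad P_*:=P-F(Du),\qquad Q:=\tr(ASAS).
\end{gather*}
By convexity, $P_*=\sup_z[\sigma\cdot z-F(z)]=F^*(\sigma)$. Moreover, \eqref{smooth} gives $F\ge0$, and $\partial_zF(z)\cdot z\ge|z|^p/c$ for $|z|\ge1$. It follows that
\begin{equation}\label{basic}
0\le P_*\le P,\qquad |\sigma|^{q'}\le c(P_*+1),\qquad |Du|^{p-1}\le c|\sigma|\ \text{ on }\{|Du|\ge1\}.
\end{equation}
We also have
\begin{equation}\label{Q}
Q=|A^{1/2}SA^{1/2}|^2\ge\tilde\nu^2[H_\mu(Du)]^{p-2}|S|^2 .
\end{equation}

\begin{lemma}\label{ident}
For all $\psi\in C^\infty(\R)$ and $\zeta\in C_c^\infty(B_1)$,
\[
\int\big[\psi(u)Q-\psi''(u)PP_*\big]\zeta\dx=\int\big[\psi'(u)(P+P_*)\,\sigma\cdot D\zeta+\psi(u)\,D^2\zeta\,\sigma\cdot\sigma\big]\dx .
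\]
\end{lemma}

\begin{proof}
We sum over repeated indices. Since $\diver\sigma=0$ and $\partial_j\sigma_i=(AS)_{ij}$, we have $\partial_i\partial_j(\sigma_i\sigma_j)=\partial_i\sigma_j\,\partial_j\sigma_i=Q$. Testing with $\psi(u)\zeta$ yields
\[
\int\psi Q\zeta\dx=\int\big[\psi''P^2\zeta+\psi'\zeta\,S\sigma\cdot\sigma+2\psi'P\,\sigma\cdot D\zeta+\psi\,D^2\zeta\,\sigma\cdot\sigma\big]\dx .
\]
Now $S\sigma\cdot\sigma=\sigma\cdot D[F(Du)]=\diver(F(Du)\sigma)$. Hence
\[
\int\psi'\zeta\,S\sigma\cdot\sigma\dx=-\int F(Du)\big[\psi''P\zeta+\psi'\,\sigma\cdot D\zeta\big]\dx .
\]
The two displays together give the claim.
\end{proof}

\begin{proposition}\label{p1}
We have
\[
\int_{B_{1/2}}\big(P_*^2+|\sigma|^{2q'}+[H_\mu(Du)]^{p-2}|S|^2\big)\dx\le cM^\chi .
\]
\end{proposition}

\begin{proof}
Fix an integer $m\ge q+(q-1)p'$, so that also $m\ge2q$. Fix $\eta\in C_c^\infty(B_1)$ with $0\le\eta\le1$ and $\eta=1$ on $B_{1/2}$. We use Lemma \ref{ident} with $\zeta=\eta^m$ and $\psi(t)=2M^2-t^2$. Writing $K:=M/\eta\ge1$ on $\{\eta>0\}$, we get
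\begin{equation}\label{abs}
\int\eta^m(Q+2PP_*)\dx\le\int_{\{\eta>0\}}c_0\,\eta^m\big(KP|\sigma|+K^2|\sigma|^2\big)\dx
\end{equation}
with $c_0\equiv c_0(n,m)\ge1$.

Where $P_*\ge2c_0K|\sigma|$, the integrand on the right is at most $\eta^m(PP_*/2+P_*^2/4)\le\eta^mPP_*$. This part is absorbed on the left.

At the remaining points, \eqref{basic} gives $|\sigma|^{q'}\le c(K|\sigma|+1)$. Thus $|\sigma|\le cK^{q-1}$ and $P\le c(1+|\sigma|)^{p'}\le cK^{(q-1)p'}$. There the integrand is at most $c\eta^mK^m=cM^m$.

We conclude that $\int_{B_{1/2}}(Q+PP_*)\dx\le cM^m$. The assertion follows from \eqref{basic} and \eqref{Q}.
\end{proof}

\begin{proposition}\label{p2}
With $s$ as in \eqref{s}, we have $\int_{B_{1/8}}|Du|^s\dx\le cM^\chi$.
\end{proposition}

\begin{proof}
\emph{Step 1: A weighted second order estimate.} Let $\beta:=s-p-1>0$. Fix a smooth nondecreasing function $g$ with $g=0$ on $[0,1]$ and $g(t)=t^\beta$ for $t\ge2$. Set $b(z):=g(|z|)z/|z|$ and $E:=\partial_zb(Du)$. The matrix $E$ is symmetric and nonnegative, and it vanishes where $|Du|\le1$. It satisfies $\tr E\le c|Du|^{\beta-1}$, and $E\ge c^{-1}|Du|^{\beta-1}\mathbb I$ where $|Du|\ge2$.

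Take a cut-off function $\eta\in C_c^\infty(B_{1/2})$ equal to $1$ on $B_{1/4}$. Test $\diver\partial_k\sigma=0$ with $\eta^2b_k(Du)$, sum over $k$, and integrate by parts once more:
\begin{align*}
\int\eta^2\tr(ASES)\dx&=-\int b_k(Du)\,\partial_k\sigma\cdot D(\eta^2)\dx\\
&=\int\big[\tr(ES)\,\sigma\cdot D(\eta^2)+D^2(\eta^2)\,\sigma\cdot b(Du)\big]\dx .
\end{align*}
On $\{|Du|\ge1\}$ we have $\tr(ASES)\ge c^{-1}|Du|^{p-2}\tr(SES)$. The Cauchy--Schwarz inequality gives $|\tr(ES)|^2\le\tr E\,\tr(SES)$. By Young's inequality,
\[
\int\eta^2|Du|^{p-2}\tr(SES)\dx\le c\int_{B_{1/2}\cap\{|Du|\ge1\}}|Du|^{s-2p}\big(|\sigma|^2+|Du|^{p-1}|\sigma|\big)\dx .
\]
By \eqref{s} and \eqref{basic}, the last integrand is at most $c|\sigma|^{2+2/(q-1)}=c|\sigma|^{2q'}$. Proposition \ref{p1} then gives
\begin{equation}\label{weighted}
\int_{B_{1/4}\cap\{|Du|\ge2\}}|Du|^{s-4}|S|^2\dx\le cM^\chi .
\end{equation}

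\emph{Step 2: Interpolation.} Fix a smooth function $h\ge0$ with $h=0$ on $[0,2]$ and $h(t)=t^{s-2}$ for $t\ge3$. Now take a cut-off function $\eta\in C_c^\infty(B_{1/4})$ equal to $1$ on $B_{1/8}$, and let $J:=\int\eta^s|Du|^s\dx$. Then
\begin{align*}
J&\le c-\int u\diver\big(\eta^sh(|Du|)Du\big)\dx\\
&\le c+cM\int_{\{|Du|\ge2\}}\eta^s|Du|^{s-2}|S|\dx+cM\int\eta^{s-1}|Du|^{s-1}\dx\\
&\le\frac J2+cM^2\int_{B_{1/4}\cap\{|Du|\ge2\}}|Du|^{s-4}|S|^2\dx+cM^s .
\end{align*}
We conclude by \eqref{weighted}.
\end{proof}

\begin{proposition}\label{p3}
If $s>n-1$ and $\alpha=1-(n-1)/s$, then $[u]_{0,\alpha;B_{1/64}}\le cM^\chi$.
\end{proposition}

\begin{proof}
Let $0<|h|\le1/32$ and $v:=u(\cdot+h)-u$. Then
\[
\int_{B_{3/32}}\big(|h|^{-s}|v|^s+|Dv|^s\big)\dx\le c\int_{B_{1/8}}|Du|^s\dx\le cM^\chi .
\]
Choose $\varrho\in(1/16,3/32)$ such that the integral of the same integrand over $\partial B_\varrho$ is at most $cM^\chi$. By \eqref{gn}, $|v|\le cM^\chi|h|^\alpha$ on $\partial B_\varrho$. The function $v$ solves $\diver(\bar A\,Dv)=0$, where $\bar A:=\int_0^1\partial_{zz}F(Du+tDv)\,{\rm d}t$ is positive definite. The maximum principle therefore extends the bound to $B_\varrho$.
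\end{proof}

\section{Theorems \ref{t1} and \ref{t2}}

It suffices to prove the estimates on concentric balls $B_{r'}$, $r'<r$, with $\osc_{B_r}u$ on the right, and then let $r'\to r$. After subtracting a constant, we replace $u$ by $u(x_0+r'x)/r'$, where $x_0$ is the centre. This does not change the integrand. So we may assume that $u$ is a minimizer in a neighbourhood of $\overline{B_1}$, and that $|u|\le M$ there, with $M\ge1$.

Let $u_\eps$ and $F_\delta$ be the mollifications of $u$ and $F$ by a radial kernel that is positive on $B_1$ and vanishes outside. For $\delta\le1$,
\[
F\le F_\delta\le cH_1^{q/2},\qquad \partial_{zz}F_\delta\ge c^{-1}H_{\mu+\delta}^{(p-2)/2}\,\mathbb I,\qquad c\equiv c(\data).
\]
The last bound comes from averaging $\eqref{ass}_3$ at the points $z-\delta y$, $y\in B_1$. For $p\le2$ one uses $|z-\delta y|\le|z|+\delta$. For $p>2$ one keeps only those $y$ with $y\cdot z\le0$ and $|y|\ge1/2$.

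Choose $\delta\equiv\delta(\eps)\le\eps$ such that $F_\delta(Du_\eps)\le F(Du_\eps)+\eps$ on $B_1$. Let $v_\eps$ be given by Lemma \ref{hh} for the integrand $F_\delta$ and the datum $u_\eps$. Then $|v_\eps|\le M$. Subtracting from $F_\delta$ its first order Taylor polynomial at the origin does not change the equation. It produces an integrand satisfying \eqref{smooth}, with $\mu+\delta$ in place of $\mu$ and with constants depending only on $\data$. Hence Propositions \ref{p1}--\ref{p3} apply to $v_\eps$, uniformly in $\eps$.

By the minimality of $v_\eps$ and Jensen's inequality,
\begin{equation}\label{limsup}
\limsup_{\eps\to0}\mathcal F(v_\eps,B_1)\le\limsup_{\eps\to0}\mathcal F(u_\eps,B_1)\le\mathcal F(u,B_1).
\end{equation}
Along a sequence, $v_\eps$ thus converges weakly in $W^{1,p}(B_1)$ to some $v\in u+W_0^{1,p}(B_1)$. Lower semicontinuity gives $\mathcal F(v,B_1)\le\mathcal F(u,B_1)$, so $v=u$ by strict convexity. Using \eqref{limsup} and lower semicontinuity again,
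\[
\int_{B_1}\Big[F(Dv_\eps)+F(Du)-2F\Big(\frac{Dv_\eps+Du}2\Big)\Big]\dx\to0 .
\]
For fixed $z_0$, the function $z\mapsto F(z)+F(z_0)-2F((z+z_0)/2)$ is positive for $z\ne z_0$ and nondecreasing along rays from $z_0$. Hence, along a subsequence, $Dv_\eps\to Du$ and $v_\eps\to u$ almost everywhere.

Fatou's lemma now gives the bounds on $Du$ and $\partial_zF(Du)$ in Theorem \ref{t2}. By Propositions \ref{p1} and \ref{p2}, the fields $[H_{\mu+\delta}(Dv_\eps)]^{(p-2)/2}Dv_\eps$ are bounded in $W^{1,2}(B_{1/8})$ by $cM^\chi$. They converge a.e.\ to $V$, which gives the bound on $DV$. Finally, the estimate of Proposition \ref{p3} passes to the limit. Scaling back proves Theorems \ref{t1} and \ref{t2}.\qed

\section{Theorem \ref{t3}}

The notation of this section is independent of that of Section \ref{apriori}. Let $d:=n-1\ge5$ and write $x=(x',x_n)\in\R^d\times\R$. We may assume that
\[
2\le p<d/2 .
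\]
Indeed $2<d/2$, and an integrand satisfying \eqref{ass}--\eqref{up} with $\mu=1$ and $p=2$ also satisfies them for every smaller $p>1$.

Fix an even function $\omega\in C_c^\infty(-1,1)$ with $\omega\ge0$, $\int\omega=1$ and $\omega(0)>0$. Let $\omega_h(y):=\omega(y_1)\cdots\omega(y_h)$ be the product kernel on $\R^h$.

\subsection{The scales}
The indices $j\in\{1,\dots,d\}$ are read modulo $d$. For every integer $k$ set
\[
a_k:=2k+1,\qquad b_k:=2k+2,\qquad l_k:=2k+3,\qquad I_k:=\{a_k,b_k\}.
\]
Since $d\ge5$,
\begin{equation}\label{ind}
I_k\cap I_{k+1}=\emptyset,\qquad l_k\notin I_{k-1}\cup I_k,\qquad l_k\ne l_{k+1}.
\end{equation}
Each index belongs to exactly two out of any $d$ consecutive pairs $I_k$. Since $2p<d$, we can fix $\lambda\in(1,2)$ and $\delta\in(0,1/3)$ such that
\begin{equation}\label{key}
\frac{2p}{d}\,\lambda^{d+1}<1-\delta\lambda .
\end{equation}
For $k\ge0$ define
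\[
\gamma_k:=2^{-k},\qquad \rho_k:=e^{-(\lambda-1)\lambda^k},\qquad \kappa_k:=\rho_k^\delta,\qquad t_k:=e^{(1-\delta)\lambda^k},
\]
so that
\begin{equation}\label{tk}
t_{k+1}=t_k\kappa_k/\rho_k .
\end{equation}
The side lengths of our boxes are given by $r_{0,j}:=1$ and
\[
r_{k+1,j}:=\begin{cases}\rho_k\,r_{k,j}&\text{if } j\in I_k\\ \gamma_k^2\,r_{k,j}&\text{if } j\notin I_k.\end{cases}
\]
Points $x$ and gradients $z$ have normalized coordinates
\[
X^k_j:=x_j/r_{k,j},\qquad Z^k_j:=r_{k,j}z_j,\qquad 1\le j\le d .
\]
Finally, let $N_k:=\max_j1/r_{k+1,j}$.

\begin{lemma}\label{scales}
There is $\eps\in(0,1)$ such that, for large $k$,
\begin{equation}\label{small}
3\max_jr_{k,j}+\kappa_k\gamma_k^{-2}\le\gamma_kt_k^{-\eps}.
\end{equation}
Moreover, as $k\to\infty$,
\begin{equation}\label{limits}
\frac{\gamma_k^2\kappa_k\kappa_{k+1}}{\rho_k}\to\infty,\qquad \frac{N_k^p}{t_k\kappa_k}\to0,
\end{equation}
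and we have
\begin{equation}\label{sum}
\sum_kt_{k+1}\prod_jr_{k,j}<\infty .
\end{equation}
\end{lemma}

\begin{proof}
We have $\max_jr_{k,j}\le\rho_{k-d}$ for $k\ge d$. Both $\rho_{k-d}$ and $\kappa_k$ are fixed negative powers of $t_k$, while $1/\gamma_k$ grows more slowly than any positive power of $t_k$. This gives \eqref{small}. The first limit in \eqref{limits} holds because $\delta(1+\lambda)<1$.

For the second limit, fix $j$ and split the integers $i<k$ into blocks of $d$ consecutive ones. Each block contains two values of $i$ with $j\in I_i$. Each number $\lambda^i$ is at most $\lambda^d$ times the average of these numbers over its block. Therefore
\[
\sum_{i<k,\ j\in I_i}(\lambda-1)\lambda^i\le\frac2d\,\lambda^d\sum_{i<k}(\lambda-1)\lambda^i=\frac2d\,\lambda^{d+k}.
\]
It follows that $N_k\le2^{(k+1)^2}\exp(2\lambda^{d+1+k}/d)$. Since $t_k\kappa_k=\exp((1-\delta\lambda)\lambda^k)$, the limit follows from \eqref{key}.

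Finally, $\prod_jr_{k,j}\le\prod_{0\le i<k}\rho_i^2=e^{2-2\lambda^k}$ and $t_{k+1}\le e^{\lambda^{k+1}}$. As $\lambda<2$, this proves \eqref{sum}.
\end{proof}

From now on we only use levels $k\ge k_0$. The integer $k_0$ is taken large, depending on $n,p,\lambda,\delta,\omega$, and the constants $c$ do not depend on $k$ or $k_0$. In particular $\gamma_k$, $\kappa_k/\gamma_k^3$ and $\rho_k/\gamma_k^2$ are as small as we wish. Thus $r_{k+1,j}\le\gamma_k^2r_{k,j}$ for all $j$.

\subsection{The integrand}
For $k\ge k_0$ define the convex functions
\begin{equation}\label{Fk}
F_k(z):=t_k\Big[Z^k_{l_k}-\gamma_k+\kappa_k\big(|Z^k_{a_k}|+|Z^k_{b_k}|+\gamma_k^{-2}|z_n|\big)\Big],
\end{equation}
and set
\begin{equation}\label{F}
G:=\sup_{k\ge k_0}(F_k)_+,\qquad F:=G*\omega_n+H_1^{p/2}.
\end{equation}
By \eqref{small},
\begin{equation}\label{lip}
F_k(0)=-\gamma_kt_k,\qquad {\rm Lip}(F_k)\le\gamma_kt_k^{1-\eps}.
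\end{equation}
So $F_k(z)>0$ forces $|z|>t_k^\eps$, and then $F_k(z)\le t_k|z|\le|z|^{1+1/\eps}$. Hence $G$ is convex and $0\le G(z)\le|z|^{1+1/\eps}$. Since $\partial_{zz}(G*\omega_n)=G*\partial_{zz}\omega_n$, the smooth integrand $F$ satisfies \eqref{ass}--\eqref{up} with $\mu=1$ and $q:=\max\{p,3+1/\eps\}$.

The next lemma says that, at level $k$, the earlier functions $F_i$ are significant only in the two directions of $I_{k-1}$.

\begin{lemma}\label{old}
If $k_0\le i<k$, then for all $z\in\R^n$
\[
F_i(z)\le t_k\Big[\sum_{j\in I_{k-1}}|Z^k_j|+\frac{\kappa_k}4\sum_{j\notin I_{k-1}}|Z^k_j|\Big]+t_i|z_n| .
\]
\end{lemma}

\begin{proof}
Let $w_{k,j}:=t_kr_{k,j}$. By \eqref{tk} and \eqref{limits},
\begin{equation}\label{w}
\kappa_kw_{k,j}=w_{k+1,j}\quad(j\in I_k),\qquad w_{k,j}\le\frac{\kappa_{k+1}}4\,w_{k+1,j}\quad(j\notin I_k).
\end{equation}
We have $F_i(z)\le\sum_jc_{i,j}|z_j|+t_i|z_n|$. Here $c_{i,j}:=w_{i,j}$ for $j=l_i$, $c_{i,j}:=\kappa_iw_{i,j}$ for $j\in I_i$, and $c_{i,j}:=0$ otherwise. We claim that, for $k_0\le i<k$,
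\[
c_{i,j}\le w_{k,j}\quad(j\in I_{k-1}),\qquad c_{i,j}\le\kappa_kw_{k,j}/4\quad(j\notin I_{k-1}).
\]
The claim is empty for $k=k_0$. Suppose it holds for $k$. By \eqref{ind}, for all $i\le k$ we then have $c_{i,j}\le\kappa_kw_{k,j}$ if $j\in I_k$, and $c_{i,j}\le w_{k,j}$ for every $j$. Now \eqref{w} gives the claim for $k+1$.
\end{proof}

\subsection{The polyhedra}
Fix a level $k$. We abbreviate
\[
X:=X^k,\qquad Y:=X^{k+1},\qquad l':=l_{k+1},
\]
and drop the subscript $k$ from $a,b,l,\gamma,\kappa,\rho$. A \emph{frame} of level $k$ is one of the following four ordered pairs of linear functions on $\R^d$:
\[
(\xi,\eta)=\pm(Y_a,Y_b)\quad\text{(positive frames)},\qquad(\xi,\eta)=\pm(Y_b,-Y_a)\quad\text{(negative frames)}.
\]
Given a frame, and $j\in I_k$, let $e_j\in\{\pm1\}$ be the sign with which $Y_j$ occurs in it. Put $W_j:=e_jX_j$, so that $\{\rho\xi,\rho\eta\}=\{W_a,W_b\}$. Let $m\colon\R^d\to\R$ be the minimum of the following affine functions, which we call \emph{pieces}:
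\[
\begin{array}{ll}
\text{type 0:}&1;\\
\text{type 1:}&4+X_l+X_j\ \text{ and }\ 4+X_l-X_j,\quad j\notin I_k\cup\{l\};\\
\text{type 2:}&4-W_a\ \text{ and }\ 4-W_b;\\
\text{type 3:}&Y_{l'}+\xi+8\ \text{ and }\ Y_{l'}+\eta-8 .
\end{array}
\]
To the frame we attach three convex open sets $K\subset U\subset T$ and a \emph{cap} $C$:
\begin{gather*}
T:=\{m>0,\ X_l<13\},\qquad U:=\{m>0,\ X_l<12\},\qquad C:=\overline U\cap\{X_l=12\},\\
K:=\{x'\in U:\text{ all pieces of types 1, 2, 3 exceed }3\text{ at }x'\}.
\end{gather*}

\begin{lemma}\label{geo}
\begin{itemize}
\item[(a)] On $T$ we have $|X_j|<17$ for all $j$, and $-1<W_j<4$ for $j\in I_k$. The set $K$ is not empty.
\item[(b)] Every cap of level $k+1$ is covered by the sets $K$ of the two positive frames of level $k$. It is also covered by those of the two negative frames.
\item[(c)] If $T$ comes from a positive frame and $T'$ from a negative one, of any levels, then $T\cap(-T')=\emptyset$.
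\end{itemize}
\end{lemma}

\begin{proof}
(a) The pieces of type 1 give $-4<X_l<13$, and $|X_j|<4+X_l$ for $j\notin I_k\cup\{l\}$. As $l'\notin I_k$, it follows that $|Y_{l'}|<17\gamma^{-2}$. The pieces of type 3 then give $W_j>-\rho(8+17\gamma^{-2})>-1$, and those of type 2 give $W_j<4$. The point with $W_a=W_b=1/2$ and all other coordinates zero lies in $K$.

(b) On a cap of level $k+1$ we have $Y_{l'}=12$ and, by the proof of (a), $|Y_j|\le16$ for all $j$. Hence $|X_j|\le16\gamma^2$, and the level $k$ pieces of types 1 and 2 exceed $3$. In every frame, $Y_{l'}+\xi+8\ge4$. At a given point, one of the two positive frames has $\eta\ge0$, and so does one of the two negative frames. In such a frame $Y_{l'}+\eta-8\ge4$.

(c) Suppose first that both frames have level $k$. Write them as $e(Y_a,Y_b)$ and $e'(Y_b,-Y_a)$, with $e,e'\in\{\pm1\}$. At a point of $T\cap(-T')$ the four numbers
\[
Y_{l'}+eY_a+8,\qquad Y_{l'}+eY_b-8,\qquad -Y_{l'}-e'Y_b+8,\qquad -Y_{l'}+e'Y_a-8
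\]
would all be positive. But the second and third add up to zero if $e'=e$, and the first and fourth do so if $e'=-e$.

When the levels differ, the signs of the frames play no role. By symmetry, let $T$ have level $k$ and let $T'$ have level $i>k$. Set $R:=Y_{l'}+\max\{|Y_a|,|Y_b|\}$. On $T$ we have $R>8$. If $i=k+1$, then $a,b\notin I_{k+1}\cup\{l'\}$ by \eqref{ind}, and the level $k+1$ pieces of type 1 give $R<4$ on $-T'$. If $i\ge k+2$, then (a) gives $|Y_j|<1$ on $-T'$ for all $j$, so $R<2$ there.
\end{proof}

\subsection{The barriers}
Given a frame of level $k$, let $\tilde m$ be the convolution of $m$ with $\omega_d$ in the variables $Y$. Each piece changes by at most $2$ when every $Y_j$ changes by at most $1$. Since $m$ is also concave,
\begin{equation}\label{mt}
\tilde m\le m\le1,\qquad \tilde m=1\ \text{ on }K,\qquad |D\tilde m|\le cN_k,\qquad |D^2\tilde m|\le cN_k^2 .
\end{equation}
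Let $\theta_k:=60\sum_{i=k_0}^k\gamma_i$ and $\theta_{k_0-1}:=0$. We may assume that $\theta_k\le1/4$ for all $k$. The barrier of the frame is
\begin{equation}\label{phi}
\phi(x):=\tilde m(x')+2\gamma X_l-\sum_{j\in I_k}r_{k,j}\Big(W_j-\frac32\Big)^2+\gamma x_n^2-30\gamma-\theta_{k-1}.
\end{equation}
We consider it on $O:=U\times(-1,1)$. By Lemma \ref{geo}(a) and \eqref{small},
\begin{equation}\label{two}
\tilde m-\theta_k\le\phi\le m-\theta_{k-1}-\gamma\qquad\text{on }O .
\end{equation}

\begin{proposition}\label{sub}
We have $\diver\partial_zF(D\phi)\ge0$ in $O$.
\end{proposition}

\begin{proof}
\emph{Step 1: $F_k$ dominates on every piece.} Let $\zeta\in\R^d\times\{0\}$ be the gradient of the sum of $2\gamma X_l$ and one of the pieces. We claim that
\begin{equation}\label{dom}
F_k(\zeta)\ge\gamma_kt_k,\qquad F_k(\zeta)-F_i(\zeta)\ge\frac{\gamma_ht_h}2\quad\text{for }i\ne k,\ \text{ where } h:=\max\{i,k\}.
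\end{equation}
Let $\mathbf e_j$ be the coordinate vectors of $\R^d$. From \eqref{ind}, \eqref{Fk} and Lemma \ref{old} we obtain the following table.
\[
\begin{array}{c|l|c|c}
\text{type}&Z^k(\zeta)-2\gamma\mathbf e_l&F_k(\zeta)/t_k&\text{bound on }F_i(\zeta)/t_k,\ i<k\\ \hline
0&0&\gamma&\kappa/2\\
1&\mathbf e_l\pm\mathbf e_j,\ \ j\notin I_k\cup\{l\}&1+\gamma&1+\kappa/2\\
2&\pm\mathbf e_j,\ \ j\in I_k&\gamma+\kappa&\kappa/2\\
3&\gamma^{-2}\mathbf e_{l'}\pm\rho^{-1}\mathbf e_j,\ \ j\in I_k&\gamma+\kappa/\rho&\kappa/\rho
\end{array}
\]
For the last entry we used $\gamma^{-2}\le\kappa/(4\rho)$, which follows from \eqref{limits}. Since $\kappa\le\gamma$, the table proves the first inequality in \eqref{dom}, and the second one for $i<k$.

Next let $i=k+1$. For types 0, 1 and 2 we have $|Z_j^{k+1}(\zeta)|\le2\gamma^2$ for all $j$. Hence
\[
F_{k+1}(\zeta)\le t_{k+1}(6\gamma^2-\gamma_{k+1})\le-\gamma_{k+1}t_{k+1}/2 .
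\]
For type 3 we have $Z^{k+1}(\zeta)=2\gamma^3\mathbf e_l+\mathbf e_{l'}\pm\mathbf e_j$, where $j\ne l'$ and $j,l'\notin I_{k+1}$. Therefore
\[
F_{k+1}(\zeta)\le t_{k+1}(1-\gamma_{k+1}+2\gamma^3)\le t_{k+1}(1-\gamma_{k+1}/2),
\]
whereas $F_k(\zeta)\ge t_k\kappa/\rho=t_{k+1}$ by \eqref{tk}.

Finally let $i\ge k+2$. For all types, $|Z^{k+1}_j(\zeta)|\le1$. So $|Z^i_j(\zeta)|\le\gamma_{i-1}^2$, and $F_i(\zeta)\le t_i(3\gamma_{i-1}^2-\gamma_i)\le-\gamma_it_i/2$. This proves \eqref{dom}.

\emph{Step 2: $F_k$ dominates near $D\phi$.} Fix $x\in O$. Call a piece \emph{active} if it equals $m$ somewhere in the cube $\{|Y_j-Y_j(x')|\le1\text{ for all }j\}$. An active piece is at most $1$ at some point of this cube, and $|Y_{l'}|\le18\gamma^{-2}$ on the cube.

Let $j\in I_k$. Exactly two pieces depend on $x_j$. The one of type 2 decreases in $W_j$, and it is not active if $W_j(x')<5/2$. The one of type 3 increases in $W_j$. It is not active if $W_j(x')>1/2$, because $\rho/\gamma^2$ is small. Consequently, in $O$,
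\begin{equation}\label{mono}
e_j\partial_j\tilde m\ge0\ \text{ where }W_j<5/2,\qquad e_j\partial_j\tilde m\le0\ \text{ where }W_j>1/2 .
\end{equation}

In particular, the two pieces are never both active. So the vectors $\zeta$ of the active pieces do not have $j$-th components of opposite signs. Hence $F_k$ is affine on their convex hull, and $F_k-F_i$ is concave there. The vector $\bar\zeta:=D(\tilde m+2\gamma X_l)(x)$ belongs to this hull. It therefore satisfies \eqref{dom}.

The sequence $\gamma_it_i^{1-\eps}$ increases for $i\ge k_0$. By \eqref{lip}, moving $\bar\zeta$ within $\bar\zeta+[-7,7]^n$ changes $F_k$ by at most $c\gamma_kt_k^{1-\eps}$, and $F_k-F_i$ by at most $c\gamma_ht_h^{1-\eps}$. These changes are smaller than the margins in \eqref{dom}. Thus $G=F_k$ on that cube. Every component of $D\phi(x)-\bar\zeta$ has modulus at most $5$. We conclude that
\begin{equation}\label{local}
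F=F_k*\omega_n+H_1^{p/2}\qquad\text{in a neighbourhood of }D\phi(x).
\end{equation}

\emph{Step 3: The differential inequality.} Since $(|\cdot|*\omega)''=2\omega$,
\begin{equation}\label{main}
\tr\big(\partial_{zz}(F_k*\omega_n)(D\phi)\,D^2\phi\big)=2t_k\kappa\Big[\sum_{j\in I_k}r_{k,j}\,\omega(\partial_j\phi)\,\partial_{jj}\phi+\frac2\gamma\,\omega(2\gamma x_n)\Big].
\end{equation}
For $j\in I_k$ we have $e_j\partial_j\phi=e_j\partial_j\tilde m+3-2W_j$. If $W_j\le1$ or $W_j\ge2$, then \eqref{mono} gives $|\partial_j\phi|\ge1$, so $\omega(\partial_j\phi)=0$. If $1<W_j<2$, then $\partial_j\tilde m$ vanishes near $x$, so $r_{k,j}\partial_{jj}\phi=-2$. The bracket in \eqref{main} is therefore at least $-4\max\omega+\omega(0)/\gamma\ge1$.

By \eqref{mt} and \eqref{phi}, $|D\phi|\le cN_k$ and $|D^2\phi|\le cN_k^2$. As $p\ge2$, the term $H_1^{p/2}$ in \eqref{local} contributes at most $cN_k^p$ in modulus. Altogether,
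\[
\diver\partial_zF(D\phi)\ge2t_k\kappa_k-cN_k^p\ge0
\]
by \eqref{limits}.
\end{proof}

\subsection{Proof of Theorem \ref{t3} concluded}\label{end}
Let
\[
\Omega':=\big\{|X_j^{k_0}|<20\text{ for all }j,\ |X^{k_0}_{l_{k_0}}|<12\big\},\qquad \Omega:=\Omega'\times(-1,1).
\]
Then $\Omega=-\Omega$. By Lemma \ref{geo}(a), $\Omega$ contains the set $O$ of every frame. The caps of level $k_0$ lie on $\partial\Omega'$.

\emph{The boundary datum.} To each frame attach the Lipschitz function $(\min\{m,13-X_l\})_+$. It equals $m$ on $U$ and vanishes outside $T$. Let $g(x)\equiv g(x')$ be the supremum of these functions over the positive frames of all levels. Put $\tilde g(x):=1-g(-x)$. Both $g$ and $\tilde g$ take values in $[0,1]$, and
\begin{equation}\label{datum}
g\ge m\ \text{ on }U\text{ for positive frames},\qquad \tilde g=1\ge m\ \text{ on }U\text{ for negative frames}.
\end{equation}
The second assertion follows from Lemma \ref{geo}(c).

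We check that $g$ has finite energy. Let $z$ satisfy $|Z_j^{k+1}|\le2$ for all $j$, and $|z_n|\le1$. By Lemma \ref{old} and \eqref{Fk}, $F_i(z)\le ct_{k+1}$ for $i\le k+1$. For $i\ge k+2$,
\[
F_i(z)\le t_i\big(6\gamma_{i-1}^2+\kappa_i\gamma_i^{-2}-\gamma_i\big)\le0 .
\]
So $G(z)\le ct_{k+1}$. The gradient of the function attached to a frame of level $k$ has $|Z_j^{k+1}|\le1$ and $z_n=0$ almost everywhere. At this gradient, $F\le ct_{k+1}+cN_k^p\le ct_{k+1}$. Moreover $|T|\le c\prod_jr_{k,j}$. By \eqref{sum}, the finite maxima that increase to $g$ have uniformly bounded energy. Hence $g\in W^{1,p}(\Omega)$ and $\mathcal F(g,\Omega)<\infty$.

\emph{The minimizer.} By the direct method, $\mathcal F(\cdot,\Omega)$ has a minimum point $u$ in $g+W_0^{1,p}(\Omega)$. Since $F\ge H_1^{p/2}$, it is a minimizer in the sense of Definition 1. The function $\tilde u(x):=1-u(-x)$ has $D\tilde u(x)=Du(-x)$. So it minimizes the same functional with datum $\tilde g$. Lemma \ref{comp} with $\phi=0$, applied to $u$ and to $\tilde u$, gives $0\le u\le1$.

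\emph{The induction.} We claim that, for every positive frame of level $k$,
\begin{equation}\label{claim}
u\ge\phi\ \text{ a.e.\ in }O,\qquad\text{and hence}\qquad u\ge1-\theta_k\ \text{ a.e.\ in }K\times(-1,1).
\end{equation}
The second inequality follows from the first by \eqref{mt} and \eqref{two}. Let $k\ge k_0$ and, if $k>k_0$, assume \eqref{claim} at level $k-1$. We show that $(\phi-u)_+$ has zero trace on the boundary of the convex polyhedron $O$. There are three cases.
\begin{itemize}
\item Near boundary points where $m=0$, \eqref{two} gives $\phi<0\le u$.
\item If $k>k_0$, then Lemma \ref{geo}(b) and the inductive assumption give $u\ge1-\theta_{k-1}$ in a neighbourhood of $C\times(-1,1)$. By \eqref{two}, $\phi\le1-\theta_{k-1}$ in $O$.
\item The rest of $\partial O$ lies on $\partial\Omega$. By \eqref{two} and \eqref{datum}, $(\phi-u)_+\le(g-u)_+$ in $O$, and the latter function has zero trace on $\partial\Omega$.
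\end{itemize}
Proposition \ref{sub} and Lemma \ref{comp} now give \eqref{claim}. The same induction, with negative frames, proves \eqref{claim} for $\tilde u$.

Thus, for every $k$, there are nonempty open sets $K,K'\subset\{|X^k_j|<17\text{ for all }j\}$ such that
\[
u\ge3/4\ \text{ a.e.\ in }K\times(-1,1),\qquad u\le1/4\ \text{ a.e.\ in }(-K')\times(-1,1).
\]
These sets shrink to the origin of $\R^d$ as $k\to\infty$. Hence $\osc_Bu\ge1/2$ for every ball $B\subset\Omega$ centred on $\{0\}\times(-1,1)$. Theorem \ref{t3} is proved.\qed

\medskip
It remains to justify Remark \ref{r1}. Suppose that $u\in W^{1,\tau}_{\loc}(\Omega)$ with $\tau>n-1$, and let $x$ lie on the segment. Comparison with constants, by Lemma \ref{comp}, gives $\osc_{\partial B_\varrho(x)}u\ge1/2$ for a.e.\ small $\varrho$. Morrey's inequality on spheres then gives $\int_{B_r(x)}|Du|^\tau\dx\ge r^{n-\tau}/c$ for small $r$. Summing over about $1/r$ disjoint balls centred on $\{0\}\times[-1/2,1/2]$ bounds the integral of $|Du|^\tau$ over a fixed compact set from below by $r^{n-1-\tau}/c$. Letting $r\to0$ gives a contradiction.

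\end{document}
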